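\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Og}{\mathcal O}
\newcommand{\Ag}{\mathcal A}
\newcommand{\Ng}{\mathcal N}
\newcommand{\Ub}{\mathbf U}
\newcommand{\lam}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{$L^p$-boundedness of wave operators for obstacles
and for perturbations of the Euclidean metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the wave operators $W_\pm$ for the Laplacian of a metric on $\R^m$, $m\ge3$, which is Euclidean outside a ball, with the Dirichlet condition on a possibly empty obstacle. We prove that, whatever the trapping, $W_\pm$ map $W^{s,p}$ to $L^p$ for $1<p\le2$ with $s$ depending only on $m$ and $p$. For $2<p<\infty$ such an $s$ exists if and only if the cut-off resolvent is polynomially bounded. For every obstacle in Euclidean space and every non-flat metric on $\R^m$, it is necessary that $s\ge(m-1)|1/2-1/p|$. For non-trapping metrics this condition is also sufficient.
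\end{abstract}

\section{Introduction}

Let $H_0=-\Delta$ in $L^2(\R^m)$, $m\ge3$. Throughout the paper we compare it with the Laplacian of a space of the following kind.

\begin{assumption}
$\Og$ is the closure of a bounded open set with smooth boundary, possibly empty, and $\Omega=\R^m\setminus\Og$ is connected. The metric $g$ is smooth on $\R^m$. For some $R_0$, we have $\Og\subset\{|x|<R_0\}$ and $g$ is Euclidean for $|x|\ge R_0$.
\end{assumption}

Let $H=-\Delta_g$ in $L^2(\Omega)=L^2(\Omega,dv_g)$ with the Dirichlet condition. Let $J=1-\chi_0$, where $\chi_0\in C_0^\infty(\R^m)$ is real and equals $1$ near $\{|x|\le R_0\}$. The following facts are classical (see \cite{RS3,Va}).
\begin{enumerate}
\item[(i)] $H$ is absolutely continuous and its spectrum is $[0,\infty)$.
\item[(ii)] The strong limits $W_\pm=\lim_{t\to\pm\infty}e^{itH}Je^{-itH_0}$ exist and do not depend on $\chi_0$. They are unitary from $L^2(\R^m)$ onto $L^2(\Omega)$, and $f(H)=W_\pm f(H_0)W_\pm^*$ for Borel functions $f$.
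\end{enumerate}
Write $W^{s,p}=\la D\ra^{-s}L^p(\R^m)$. If $W_\pm$ belong to $\Bb(W^{s,p},L^p)$ and to $\Bb(W^{s',q'},L^{q'})$, then (ii) gives
\begin{equation}\label{transfer}
\|f(H)\|_{\Bb(L^q,L^p)}\le C\|\la D\ra^{s+s'}f(H_0)\|_{\Bb(L^q,L^p)}
\end{equation}
with $C$ independent of $f$. We ask for which $s$ and $p$ the wave operators belong to $\Bb(W^{s,p},L^p(\Omega))$.

For $-\Delta+V$ this question has a long history. Yajima \cite{Y1} proved boundedness in all $L^p$ when zero energy is regular, and Beceanu \cite{Be} reached a scaling-critical class of potentials in $\R^3$. With a threshold singularity, the range of $p$ depends on the decay of the zero energy solutions. Sufficient conditions are in \cite{GG}, their necessity is in \cite{Y2}, and the end points are treated in \cite{CMY}. There are also results for point interactions \cite{DMSY} and for critical magnetic potentials \cite{DGZ}. Hoshiya and Taira \cite{HT} showed that a slowly decaying potential on the line can destroy boundedness for all $p\ne2$.

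In all these works the principal part of the operator is $-\Delta$, and rays of high energy are straight. When rays are bent or reflected, the question has to our knowledge remained open. Two earlier results are closest to ours. For non-trapping geometries the scattering matrix is described by Fourier integral operators (\cite{Gu}). Guillarmou, Hassell and Sikora \cite{GHS} proved $L^p$ estimates for the spectral measure of non-trapping manifolds, and showed that quasimodes destroy them at high energy.

Put $\vartheta(p)=|1/2-1/p|$ and $G(\lam)=(H-(\lam+i0)^2)^{-1}$. We say that the resolvent is \emph{polynomially bounded} if for each ball $B$ there are $C,N$ with $\|1_BG(\lam)1_B\|_{\Bb(L^2)}\le C\lam^N$ for $\lam\ge1$. The first theorem makes no assumption on the rays.

\begin{theorem}\label{th1}
\begin{enumerate}
\item[{\rm(1)}] $W_\pm\Phi(H_0)\in\Bb(L^p(\R^m),L^p(\Omega))$ for $\Phi\in C_0^\infty(\R)$ and $1\le p<\infty$.
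\item[{\rm(2)}] There is a constant $A_*$, depending only on $m$, such that $W_\pm\in\Bb(W^{s,p},L^p)$ for $1<p\le2$ and $s>A_*\vartheta(p)$.
\item[{\rm(3)}] If $W_\pm\in\Bb(W^{s,p},L^p)$ for some $2<p<\infty$ and some $s$, then the resolvent is polynomially bounded. In this case every $1<p<\infty$ admits such an $s$.
\end{enumerate}
\end{theorem}

If $\Og=\emptyset$ and $g$ is flat, there is an isometry $\phi$ from $(\R^m,g)$ onto Euclidean space which is the identity for $|x|\ge R_0$, and $W_\pm u=u\circ\phi$. Other metrics, and all Euclidean obstacles, cost derivatives.

\begin{theorem}\label{th2}
Suppose either that $\Og=\emptyset$ and $g$ is not flat, or that $\Og\ne\emptyset$ and $g$ is Euclidean. If $1<p<\infty$ and $W_\pm\in\Bb(W^{s,p},L^p)$, then $s\ge(m-1)\vartheta(p)$. In particular, $W_\pm$ are bounded in $L^p$ only for $p=2$.
\end{theorem}

We call $(\Omega,g)$ \emph{non-trapping} if, for each $\chi\in C_0^\infty(\R^m)$, the kernel of $\chi H^{-1/2}\sin(t\sqrt H)\chi$ is smooth for large $t$. This holds when the geodesics, generalized at the boundary, leave every compact set in a uniform time (\cite{MS}).

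\begin{theorem}\label{th3}
Let $(\Omega,g)$ be non-trapping and $1<p<\infty$.
\begin{enumerate}
\item[{\rm(1)}] $W_\pm\in\Bb(W^{s,p},L^p)$ for $s=m\vartheta(p)$.
\item[{\rm(2)}] If $\Og=\emptyset$, the same is true for $s=(m-1)\vartheta(p)$. Hence, for non-flat $g$, $W_\pm\in\Bb(W^{s,p},L^p)$ if and only if $s\ge(m-1)\vartheta(p)$.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) By Theorem \ref{th1}, the set of $p\in(1,\infty)$ with a finite loss is either $(1,\infty)$ or $(1,2]$. The first case covers non-trapping geometries and the hyperbolic trapping of \cite{Ik,NZ}. The second occurs whenever there are unit vectors $v_j$, supported in a fixed ball, with $(H-\lam_j^2)v_j=O(\lam_j^{-\infty})$ and $\lam_j\to\infty$. Such quasimodes are constructed near stable closed geodesics in \cite{Ra}.

(2) We do not determine the best exponent for non-trapping obstacles. For Euclidean $g$ it lies between $(m-1)\vartheta(p)$ and $m\vartheta(p)$. We make no attempt to optimize $A_*$.
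\end{remark}

The method for Theorem \ref{th1} comes from Yajima \cite{Y2}. He writes the singular part of $W_\pm$ as a one-dimensional singular integral acting on spherical means, and estimates it by weighted inequalities for the Hilbert transform. We apply this to the singularities which trapping creates at high energies. Their number is unbounded and nothing is known about their form. Two facts replace the threshold expansions of \cite{Y2}: the resolvent seen from outside has polynomially bounded total variation, and the resulting singular integral is one-sided.

Since $W_+u=\overline{W_-\bar u}$, we treat only $W=W_-$. We write $\omega_{m-1}$ for the area of $\mathbb S^{m-1}$, $M(r,u)$ for the mean of $u$ over $\{|x|=r\}$, and $\check F(t)=\int e^{it\lam}F(\lam)d\lam$. Operator norms without a subscript are taken in $L^2$. The letter $A$ denotes exponents which depend only on $m$ and on the number of derivatives taken, and which may change from line to line.

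Section 2 collects estimates for resolvents and two tools from harmonic analysis. Section 3 expresses $W$ through spherical means and disposes of bounded energies. Theorems \ref{th1}, \ref{th2} and \ref{th3} are proved in Sections 4, 5 and 6 respectively.

\section{Preliminaries}

\subsection{The free resolvent and the free wave equation}

Let $G_0(\lam)=(H_0-(\lam+i0)^2)^{-1}$ and let $e_0(\lam)d\lam$ be the spectral measure of $|D|$. For $\lam>0$ they are convolutions with
\begin{gather}
G_0(\lam,x)=\lam^{m-2}e^{i\lam|x|}\alpha(\lam|x|),\qquad
e_0(\lam,x)=\lam^{m-1}\sum_\pm e^{\pm i\lam|x|}\beta_\pm(\lam|x|),\label{ker}\\
|\alpha^{(k)}(r)|\le C_kr^{-k}\bigl(r^{2-m}+r^{-\frac{m-1}2}\bigr),\qquad
|\beta_\pm^{(k)}(r)|\le C_k\la r\ra^{-\frac{m-1}2-k}.\label{symb}
\end{gather}
Set $P=\sqrt H$, $S(t)=P^{-1}\sin tP$ and $S_0(t)=|D|^{-1}\sin t|D|$. Then $G(\lam)=\int_0^\infty e^{it\lam}S(t)dt$ for ${\rm Im}\,\lam>0$, and likewise for $G_0$.

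If $f$ is supported in $\{|x|\le R\}$, $t\ge0$ and $j=0,1$, then $\pa_t^jS_0(t)f$ is supported in $\{|x|\le t+R\}$ and
\begin{equation}\label{decay}
|\pa_t^jS_0(t)f(x)|\le C_R\|f\|_{C^{m+2}}\la t\ra^{-\frac{m-1}2}\la t-|x|\ra^{-\frac32}.
\end{equation}
Indeed, Huygens' principle holds for odd $m$, and for even $m\ge4$ the standard bound has $\la t-|x|\ra^{-(m-1)/2}$. For $|x|\le t-R-1$ the fundamental solution is smooth, and any negative Sobolev norm of $f$ may be used in \eqref{decay}.

\subsection{The resolvent of $H$}

We use three known results.
\begin{enumerate}
\item[(G1)] (\cite{Va}) For each ball $B$, $1_BG(\lam)1_B$ is continuous on $\{{\rm Im}\,\lam\ge0\}\setminus\{0\}$ and smooth on $\R\setminus\{0\}$. Since $m\ge3$, it is bounded near $0$.
\item[(G2)] (Burq \cite{Bu}, Cardoso and Vodev \cite{CV}) If $R_0$ is large enough, as we assume from now on, then $\|1_\Ag G(\lam)1_\Ag\|\le C/\lam$ for $\lam\ge1/4$ and every bounded $\Ag\subset\{|x|>R_0\}$. No condition on trapping is needed.
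\item[(G3)] (Vainberg's parametrix, \cite[Chapter X]{Va}) If $(\Omega,g)$ is non-trapping and $\chi\in C_0^\infty(\R^m)$, there is $\zeta\in C_0^\infty(\R)$ such that
\[
\chi G(\lam)\chi=\int_0^\infty e^{it\lam}\zeta(t)\chi S(t)\chi\,dt+G^\sharp(\lam).
\]
Here $G^\sharp$ has a smooth kernel whose derivatives, including those in $\lam$, are $O(\lam^{-\infty})$ as $\lam\to\infty$.
\end{enumerate}

Take $\chi_0$ equal to $1$ for $|x|\le R_0+1$ and to $0$ for $|x|\ge R_0+2$. Take $\chi_1$ equal to $1$ for $|x|\le R_0+3$ and to $0$ for $|x|\ge R_0+4$. Put
\begin{gather*}
Q=[\Delta,\chi_0],\qquad Q_1=[\Delta,\chi_1],\qquad T(\lam)=Q_1G(\lam)Q,\\
B=\{|x|<R_0+6\},\quad \Ag=\{R_0<|x|<R_0+6\},\quad \Ng(\lam)=1+\|1_BG(\lam)1_B\|.
\end{gather*}
Formula \eqref{vodev} below is the infinitesimal form of an identity of Vodev \cite{Vo}.

\begin{lemma}\label{lres}
Between compactly supported cut-offs we have
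\begin{gather}
(1-\chi_1)GQ=G_0T,\label{far}\\
\pa_\lam G=2\lam\,G(1-J^2)G+(J-GQ)(\pa_\lam G_0)(J+QG).\label{vodev}
\end{gather}
For $k\ge0$,
\begin{equation}\label{der}
\|1_B\pa_\lam^kG(\lam)1_B\|\le
\begin{cases}C\lam^{-k},&0<\lam\le2,\\ C\lam^A\Ng(\lam)^{k+1},&\lam\ge1/2.\end{cases}
\end{equation}
The operator $T(\lam)$ has a smooth kernel supported in $|z|,|w|\le R_0+4$, and for ${\rm Im}\,\lam\ge0$, $\lam\ne0$,
\begin{equation}\label{Tker}
|\pa_\lam^kT(\lam;z,w)|\le C\la\lam\ra^A\sum_{j\le k}\|1_\Ag\pa_\lam^jG(\lam)1_\Ag\|.
\end{equation}
\end{lemma}

\begin{proof}
Let ${\rm Im}\,\lam>0$. Applying $H_0-\lam^2$ gives \eqref{far} and $JG=G_0(J+QG)$. The transpose of the latter is $GJ=(J-GQ)G_0$. Insert both in
\[
\pa_\lam G=2\lam G(1-J^2)G+2\lam(GJ)(JG).
\]
This gives \eqref{vodev}, and the identities extend to real $\lam$ by (G1).

By interior elliptic estimates, the norms of $Q\pa_\lam^jG1_B$ and of its transpose are at most $C\la\lam\ra^A(1+\sum_{i\le j}\|1_B\pa_\lam^iG1_B\|)$. By \eqref{ker}, $\|1_B\pa_\lam^kG_01_B\|$ is $O(\lam^{-k})$ for small $\lam$ and $O(\lam^A)$ for large $\lam$. Hence \eqref{der} follows from (G1) and \eqref{vodev} by induction.

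The supports of $\nabla\chi_1$ and $\nabla\chi_0$ are disjoint compact subsets of $\Ag$. Near their product, the kernel of $G(\lam)$ solves the Helmholtz equation in each variable. Elliptic regularity, applied to this equation and to its $\lam$-derivatives, gives \eqref{Tker}.
\end{proof}

\subsection{Tools from harmonic analysis}

The weight which we shall meet is not an $A_p$ weight for small $p$. We use the following elementary case of the theory of one-sided weights (cf.\ \cite{Sa}).

\begin{lemma}\label{lone}
Let $1<p<\infty$, $\kappa\ge0$ and $\varrho(t)=(1+\max(t,0))^\kappa$. For $F\in C_0^1(\R)$ put
\[
K=\int_\R|F'(\lam)|d\lam+\int_0^\infty(1+t)^\kappa|\check F(t)|dt .
\]
Then $\|\varrho\,(\check F*h)\|_{L^p(\R)}\le C_pK\|\varrho h\|_{L^p(\R)}$.
\end{lemma}

\begin{proof}
We have $F=\int1_{(\lam,\infty)}F'(\lam)d\lam$. By the boundedness of the Hilbert transform, convolution with $\check F$ has norm at most $C_pK$ in $L^p(\R)$. Write $\check F=k_++k_-$ with $k_\pm$ supported in $\pm t\ge0$. Since $\varrho(t)\le(1+|t-t'|)^\kappa\varrho(t')$, Young's inequality bounds convolution with $k_+$ by $K$, with or without the weight. Thus $k_-$ has unweighted norm at most $C_pK$.

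The value $(k_-*h)(t)$ depends only on $h|_{[t,\infty)}$. Therefore
\[
\|k_-*h\|_{L^p(a,\infty)}^p\le(C_pK)^p\|h\|_{L^p(a,\infty)}^p,\qquad -\infty\le a<\infty .
\]
Integrate this against the positive measure $d(\varrho^p)(a)$ and add the case $a=-\infty$.
\end{proof}

We also need the theorem of Seeger, Sogge and Stein \cite{SSS}. For its second part see also \cite{Ru}.

\begin{theorem}\label{sss}
Let $Y$ be a compactly supported Fourier integral operator of order $-s$ between $m$-dimensional manifolds, associated with a local canonical graph. Let $1<p<\infty$.
\begin{enumerate}
\item[{\rm(1)}] If $s\ge(m-1)\vartheta(p)$, then $Y$ is bounded in $L^p$. The bound is uniform for compact smooth families of such graphs and bounded sets of symbols.
\item[{\rm(2)}] This condition on $s$ is necessary if $Y$ is elliptic at a point where the projection of the graph to the product of the two manifolds has rank $2m-1$.
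\end{enumerate}
\end{theorem}

\section{Reduction to the high energy analysis}

Since $HJ-JH_0=Q$, the stationary representation of $W$ reads
\begin{equation}\label{stat}
Wu=Ju-\int_0^\infty G(\lam)Qe_0(\lam)u\,d\lam,\qquad \hat u\in C_0^\infty(\R^m\setminus\{0\}).
\end{equation}
Choose $\psi\in C_0^\infty((1/2,2))$ with $\sum_{\mu\in2^{\mathbb Z}}\psi(\lam/\mu)=1$ for $\lam>0$. Put $\psi_\mu=\psi(|D|/\mu)$ and $W_\mu=W\psi_\mu$. For $F$ supported in $[\mu/2,2\mu]$ define
\begin{equation}\label{Z}
Z(F)u(x)=\omega_{m-1}\int_0^\infty F(\lam)G_0(\lam,x)
\Bigl(\int_0^\infty e_0(\lam,\rho)M(\rho,u)\rho^{m-1}d\rho\Bigr)d\lam .
\end{equation}
This is the radial operator of \cite{Y2}, with a general multiplier $F$. Let $B'=\{|x|<R_0+5\}$ and $F_{z,w}(\lam)=\psi(\lam/\mu)T(\lam;z,w)$. By \eqref{far} and \eqref{stat}, for $x\notin B'$,
\begin{equation}\label{super}
W_\mu u(x)=\psi_\mu u(x)-\iint\bigl(Z(F_{z,w})u(\cdot+w)\bigr)(x-z)\,dz\,dw .
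\end{equation}
Here $z,w$ stay in a fixed ball and $|x-z|\ge1$. So, outside $B'$, it suffices to estimate the norm $\|Z(F)\|_p$ of $Z(F)$ from $L^p(\R^m)$ to $L^p(|x|\ge1)$, uniformly for $F=F_{z,w}$.

\begin{proposition}\label{psmooth}
Let $1\le p<\infty$ and $\Ng_\mu=\sup_{\mu/2\le\lam\le2\mu}\Ng(\lam)$. Then
\[
\|W_\mu-J\psi_\mu\|_{\Bb(L^p)}\le
\begin{cases}C\mu^{(m-2)/p},&\mu\le1,\\ C(\mu\Ng_\mu)^A,&\mu\ge1.\end{cases}
\]
\end{proposition}

\begin{proof}
Put $K=C$ for $\mu\le1$ and $K=C(\mu\Ng_\mu)^A$ for $\mu\ge1$. By Lemma \ref{lres}, $F=F_{z,w}$ satisfies $|F^{(k)}|\le K\mu^{-k}$ for $k\le m+2$. Integration by parts in \eqref{Z} bounds the kernel of $Z(F)$ by
\[
CK\mu^{2m-2}\bigl(|\mu x|^{2-m}+|\mu x|^{-\frac{m-1}2}\bigr)\la\mu y\ra^{-\frac{m-1}2}\la\mu(|x|-|y|)\ra^{-m-2}.
\]
Its integral in $x$ is at most $CK\mu^{m-2}$. For $|x|\ge1$, its integral in $y$ is at most $CK\max(1,\mu^{m-2})$. Schur's test gives the required bound outside $B'$.

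For $x\in B'\cap\Omega$, the kernel of $J\psi_\mu-W_\mu$ is
\[
(2\pi)^{-m}\int e^{-iy\xi}\psi(|\xi|/\mu)\sigma(x,\xi)d\xi,\qquad
\sigma(\cdot,\xi)=G(|\xi|)Qe^{i\xi\cdot}.
\]
By \eqref{der} and elliptic regularity up to the boundary, $|\pa_\xi^\gamma\sigma|\le K\mu^{-|\gamma|}$ for $|\gamma|\le m+1$. So the kernel is bounded by $CK\mu^m\la\mu y\ra^{-m-1}$, and the norm from $L^p$ to $L^\infty(B'\cap\Omega)$ is at most $CK\mu^{m/p}$.
\end{proof}

Summing over $\mu\le\mu_0$ proves statement (1) of Theorem \ref{th1}. If $\|W_\mu\|_{\Bb(L^p)}\le C\mu^{s_0}$ for $\mu\ge1$, summation over these $\mu$ gives $W\in\Bb(W^{s,p},L^p)$ for $s>s_0$. Hence Proposition \ref{psmooth} also proves the second sentence of statement (3).

\section{Proof of Theorem \ref{th1}}

\subsection{The case $1<p\le2$}

Let $\mu\ge1$. The derivatives of $F_{z,w}$ can be exponentially large in $\mu$. The next lemma shows that its total variation cannot.

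\begin{lemma}\label{lvar}
Uniformly in $z$ and $w$, $\sup|F_{z,w}|+\int|F_{z,w}'|d\lam\le C\mu^A$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{Tker} and (G2). The coefficients of $Q$ are supported in $\Ag$. So (G2) and elliptic regularity bound the last term of \eqref{vodev}, placed between two factors $1_\Ag$, by $C\lam^A$. As $G$ is equal to its transpose,
\[
\|1_\Ag\pa_\lam G1_\Ag\|\le C\lam\|1_\Ag G1_B\|^2+C\lam^A .
\]
By \eqref{Tker}, it now suffices to prove
\begin{equation}\label{hs}
\int_{\mu/2}^{2\mu}\|1_\Ag G(\lam)1_B\|^2d\lam\le C\mu^m .
\end{equation}

We use Kato's smoothing argument \cite{Ka} in Hilbert--Schmidt norm. Let $e(\lam)=\frac{2\lam}\pi{\rm Im}\,G(\lam)$ be the spectral density of $P$, and let $I=[\mu/4,4\mu]$. For $\mu/2\le\lam\le2\mu$, the operator $1_\Ag G(\lam)1_B$ differs by $O(\mu^{-2})$ in norm from
\[
X(\lam)=\int_I\frac{1_\Ag e(\lam')1_B}{\lam'^2-(\lam+i0)^2}\,d\lam' .
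\]
Let $f\in L^2(B\cap\Omega)$. Since $e(\lam')\ge0$, the Schwarz inequality and (G2) give $\|1_\Ag e(\lam')f\|^2\le C\la f,e(\lam')f\ra$. The Hilbert transform is bounded on $L^2$ functions with values in a Hilbert space. Hence
\[
\int_{\mu/2}^{2\mu}\|X(\lam)f\|^2d\lam\le C\int_I\|1_\Ag e(\lam')f\|^2d\lam'\le C\|1_I(P)f\|^2 .
\]
Sum over an orthonormal basis of $L^2(B\cap\Omega)$. The heat kernel of $H$ is $O(t^{-m/2})$, so
\[
\int_{\mu/2}^{2\mu}\|X(\lam)\|_{HS}^2d\lam\le C\|e^{-H/\mu^2}1_B\|_{HS}^2\le C\mu^m .
\]
This proves \eqref{hs}.
\end{proof}

\begin{lemma}\label{lcaus}
Uniformly in $z$ and $w$, $|\check F_{z,w}(t)|\le C\mu^A\la t\ra^{-m-2}$ for $t\ge0$.
\end{lemma}

\begin{proof}
For $t\le1$ use Lemma \ref{lvar}. Let $t\ge1$. The function $T(\lam;z,w)$ is holomorphic for ${\rm Im}\,\lam>0$. By \eqref{Tker} it is $O(\mu^A/{\rm Im}\,\lam)$ when ${\rm Re}\,\lam\sim\mu$ and $0<{\rm Im}\,\lam\le\mu$. Extend $\psi$ to a function $\tilde\psi$, supported near ${\rm supp}\,\psi$, with $|\bar\pa\tilde\psi(\lam)|\le C|{\rm Im}\,\lam|^{m+2}$. Stokes' formula in the upper half plane gives
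\[
|\check F_{z,w}(t)|\le C\mu^A\int_0^\infty e^{-t\eta}\eta^{m+1}d\eta=C'\mu^At^{-m-2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lZ}
For $1<p\le2$, $\|Z(F_{z,w})\|_p\le C_p\mu^A$.
\end{lemma}

\begin{proof}
Write $F=F_{z,w}$ and $r=|x|\ge1$. Multiply the amplitudes in \eqref{ker} by a cut-off in $\lam/\mu\in(1/4,4)$ and expand them in Fourier series. On the support of $F$ we obtain
\[
\lam^{m-2}\alpha(\lam r)=\mu^{m-2}\sum_ja_j(r)e^{ij\lam/\mu},\qquad
\lam^{m-1}\beta_\pm(\lam\rho)=\mu^{m-1}\sum_kb_k^\pm(\rho)e^{ik\lam/\mu}.
\]
By \eqref{symb}, for every $N$,
\[
|a_j(r)|\le C_N\la j\ra^{-N}r^{-\frac{m-1}2},\qquad
|b^\pm_k(\rho)|\le C_N\la k\ra^{-N}\la\rho\ra^{-\frac{m-1}2}.
\]
Define $h_k^\pm(\mp\rho)=b_k^\pm(\rho)\rho^{m-1}M(\rho,u)$ for $\rho>0$, and $h_k^\pm=0$ on the other half line. Then
\[
Z(F)u(x)=\omega_{m-1}\mu^{2m-3}\sum_{j,k,\pm}a_j(r)\,(\check F*h_k^\pm)\Bigl(r+\frac{j+k}\mu\Bigr).
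\]

Let $\kappa=(m-1)(1/p-1/2)\ge0$, and let $\varrho$ be as in Lemma \ref{lone}. We have $\la\rho\ra^{\kappa-(m-1)/2}\rho^{m-1}\le\rho^{(m-1)/p}$. H\"older's inequality on spheres therefore gives
\[
\|\varrho h_k^\pm\|_{L^p(\R)}\le C_N\la k\ra^{-N}\|u\|_p .
\]
On the other side,
\[
r^{\frac{m-1}p-\frac{m-1}2}=r^\kappa\le(1+|j+k|)^\kappa\varrho\bigl(r+(j+k)/\mu\bigr).
\]
By Lemmas \ref{lvar} and \ref{lcaus}, Lemma \ref{lone} applies with $K\le C\mu^A$. The series in $j,k$ converges for large $N$.
\end{proof}

Inside $B'$, unitarity and Bernstein's inequality give
\[
\|W_\mu u\|_{L^p(B'\cap\Omega)}\le C\|\psi_\mu u\|_2\le C\mu^{m/2}\|u\|_p .
\]
Together with \eqref{super} and Lemma \ref{lZ}, this shows $\|W_\mu\|_{\Bb(L^q)}\le C_q\mu^A$ for all $1<q\le2$. Interpolate with $\|W_\mu\|\le C$ and take $q$ close to $1$. Statement (2) follows with $A_*=2A$.

Let us compare this argument with \cite{Y2}. In both, passing to spherical means turns the $L^p$ norm into a one-dimensional norm with a power weight. Ours is $r^{\kappa p}$, which is an $A_p$ weight only for $p>2m/(m+1)$. In \cite{Y2}, small $p$ is reached by further integrations by parts in $\lam$, which trapping forbids here. We use instead that a wave cannot leave the obstacle before it has arrived. This is Lemma \ref{lcaus}, and it makes increasing weights harmless.

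\subsection{The case $2<p<\infty$}

It remains to prove the first sentence of statement (3). Suppose $W\in\Bb(W^{s,p},L^p)$, where we may take $s\ge0$. Lemma \ref{lres} remains valid when $B$ is replaced by any larger ball, so it suffices to bound $\Ng(\mu)$ for real $\mu\ge1$.

Let $f_1,f_2$ be unit vectors in $L^2(B\cap\Omega)$. They are bounded in $L^{p'}$, hence $W^*f_j$ are bounded in $W^{-s,p'}$. The Hausdorff--Young inequality gives $\|\widehat{W^*f_j}\|_{L^p(|\xi|\le4\mu)}\le C\mu^s$. By the intertwining property,
\[
\la f_1,e(\lam)f_2\ra=\frac{\lam^{m-1}}{(2\pi)^m}\int_{\mathbb S^{m-1}}\overline{\widehat{W^*f_1}(\lam\omega)}\,\widehat{W^*f_2}(\lam\omega)\,d\omega .
\]
This function has norm at most $C\mu^{2s+m}$ in $L^{p/2}([\mu/4,4\mu])$. As $p/2>1$, the spectral theorem and the boundedness of the Hilbert transform yield
\begin{equation}\label{Lp2}
\|\la f_1,G(\cdot)f_2\ra\|_{L^{p/2}([\mu/2,2\mu])}\le C\mu^{2s+m}.
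\end{equation}

By \eqref{der} with $k=1$, the function $1/\Ng$ has Lipschitz constant $O(\mu^A)$ on $[\mu/2,2\mu]$. Put $\varepsilon=c\mu^{-A}\Ng(\mu)^{-1}$ with $c$ small. For $|\lam-\mu|\le\varepsilon$ we get $\Ng(\lam)\le2\Ng(\mu)$. Then, by \eqref{der} again,
\[
\|1_B(G(\lam)-G(\mu))1_B\|\le\Ng(\mu)/8 .
\]
If $\Ng(\mu)\ge2$, choose $f_1,f_2$ with $|\la f_1,G(\mu)f_2\ra|\ge\Ng(\mu)/4$. Then \eqref{Lp2} gives $\Ng(\mu)\varepsilon^{2/p}\le C\mu^{2s+m}$, and hence
\[
\Ng(\mu)^{1-2/p}\le C\mu^{2s+m+A}.
\]
The resolvent is polynomially bounded, and Theorem \ref{th1} is proved.

\section{Proof of Theorem \ref{th2}}

\subsection{Reduction to a rank condition}

Let $a(\xi)$ be a symbol which vanishes near $0$, and let $u$ have compact support. Put
\[
u_0(t)=e^{-it|D|}a(D)u,\qquad w(t)=e^{-itP}Wa(D)u .
\]
By \eqref{stat} and the intertwining property,
\begin{equation}\label{time}
w(t)=Ju_0(t)+v(t),\qquad v(t)=-\int_{-\infty}^tS(t-t')Qu_0(t')dt' .
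\end{equation}
We write $\vec w=(w,\pa_tw)$. The groups $\Ub(t)$ and $\Ub_0(t)$ are those of the wave equations for $H$ and $H_0$, acting on Cauchy data. The first component is denoted by $[\,\cdot\,]_1$.

For $(y,\eta)\in T^*\R^m\setminus0$, follow the ray of $(\Omega,g)$ which agrees with $(y+t\eta/|\eta|,\eta)$ for $t\ll0$. Let $(x(y,\eta),\xi(y,\eta))$ be its value at $t=0$. If $\Og=\emptyset$, this is a homogeneous canonical map defined everywhere, even if $g$ is trapping. If $\Og\ne\emptyset$, we use it only near a ray with one transversal reflection.

\begin{lemma}\label{lrank}
If $\pa_\eta x(y_0,\eta_0)$ has rank $m-1$ and $W\in\Bb(W^{s,p},L^p)$, then $s\ge(m-1)\vartheta(p)$.
\end{lemma}

\begin{proof}
Let $a$ be of order $-s$, elliptic at $\eta_0$ and supported in a narrow cone. Let $\chi'$ and $\chi$ be cut-offs near $y_0$ and $x(y_0,\eta_0)$. Then $Y=\chi Wa(D)\chi'$ is bounded in $L^p$.

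Take $t_0$ large. By non-stationary phase, $u\mapsto Qe^{-it|D|}a(D)\chi'u$ has a smooth kernel which is $O(|t|^{-\infty})$ for $t\le-t_0$. Since $\|S(t)\|\le|t|$, the data $\vec v(-t_0)$ lie in the domain of every power of $H$. So, up to a smoothing operator,
\[
Yu=\chi[\Ub(t_0)J\vec u_0(-t_0)]_1,
\]
where $u_0$ is formed from $\chi'u$. By geometrical optics (\cite{Du}, and \cite{Ch} for the reflection), this is a Fourier integral operator of order $-s$. It is associated with the above map and is elliptic at $(y_0,\eta_0)$. The projection of the graph to $(x,y)$ has rank $m+{\rm rank}\,\pa_\eta x=2m-1$. Apply Theorem \ref{sss} (2).
\end{proof}

\subsection{The case of an obstacle}

Let $z_0$ be a point of $\Og$ farthest from the origin, and let $\nu(z)$ be the outer unit normal of $\Og$. The principal curvatures at $z_0$ are positive. Take $y_0=z_0-\nu(z_0)$ and $\eta_0=-\nu(z_0)$.

For $\eta$ near $\eta_0$, the ray is reflected exactly once before time $0$, transversally, at a point $z$ near $z_0$. The map $\eta/|\eta|\mapsto z$ is a local diffeomorphism. The point $x(y_0,\eta)$ is the mirror image of $y_0$ in the tangent plane at $z$:
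\[
x=y_0-2\bigl((y_0-z)\cdot\nu(z)\bigr)\nu(z).
\]
Hence $dx=2\,d\nu$ at $z_0$. This has rank $m-1$, and Lemma \ref{lrank} applies.

\subsection{The case of a metric}

Let $\Og=\emptyset$, and let $r$ be the largest rank of $\pa_\eta x(y,\eta)$ for $|y|>R_0$ and $\eta\ne0$. By homogeneity, $r\le m-1$. The following lemma completes the proof of Theorem \ref{th2}. Its first step is modelled on the argument of Hartman and Nirenberg \cite{HN} for the rulings of flat hypersurfaces.

\begin{lemma}
If $r\le m-2$, then $g$ is flat.
\end{lemma}

\begin{proof}
(1) We first show that $r=0$. The set
\[
\Lambda=\{(x(y,\eta),y;\xi(y,\eta),-\eta):|y|>R_0,\ \eta\ne0\}
\]
is a closed conic Lagrangian submanifold of $T^*(\R^m\times\{|y|>R_0\})\setminus0$. Near a point where its projection to the base has the maximal rank $m+r$, that rank is constant. There $\Lambda$ coincides with the conormal bundle of a submanifold of codimension $m-r$ (\cite[Section 3.7]{Du}).

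Fix such a point $\zeta_0$, with parameters $(y_0,\eta_0)$. Call the submanifold $\Sigma$, and let $E$ be its conormal space at the base point of $\zeta_0$. Let $U$ be the interior, relative to $E$, of
\[
\{\zeta\in E\cap\Lambda:\ T_\zeta\Lambda=T_\zeta N^*\Sigma\}.
\]
Then $\zeta_0\in U$. We claim that $U$ is closed in $E\setminus\{0\}$.

Let $\zeta\ne0$ be a limit of points of $U$. By continuity, $\zeta\in\Lambda$ and $T_\zeta\Lambda=T_\zeta N^*\Sigma$. So the rank at $\zeta$ is maximal. Near $\zeta$ we thus have $\Lambda=N^*\Sigma'$, where $\Sigma'$ has the same tangent space as $\Sigma$ at the base point. The space $T_{\zeta'}N^*\Sigma$ determines, and is determined by, this tangent space and the second fundamental form of $\Sigma$ in the direction $\zeta'$. That form is linear in $\zeta'\in E$. The forms of $\Sigma$ and $\Sigma'$ agree on the part of $U$ near $\zeta$, which is open and non-empty. Hence they agree on $E$, and $\zeta\in U$.

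Since $\dim E\ge2$, the set $E\setminus\{0\}$ is connected and equals $U$. In particular $-\zeta_0\in U$, so $\pa_\eta x$ has rank $r$ at both $(y_0,\eta_0)$ and $(y_0,-\eta_0)$. One of the two half lines from $y_0$ in the directions $\pm\eta_0$ misses $\{|x|\le R_0\}$. Near the corresponding point we have $x(y,\eta)=y$. Hence $r=0$.

(2) It follows that $x(y,\eta)$ is independent of $\eta$, and so equals $y$, for all $|y|>R_0$. Let $\gamma$ be a geodesic which agrees with $y+t\omega$, $|\omega|=1$, for $t\ll0$. Then $\gamma(t)=x(y+t\omega,\omega)$. Thus $\gamma(t)=y+t\omega$ whenever $|y+t\omega|>R_0$.

Let $y,y'$ lie on the sphere $|x|=R_0+1$. A minimizing geodesic from $y$ to $y'$ stays in the closed ball, by convexity, and so is part of such a $\gamma$. Denote its length by $\ell$. If $|y+\ell\omega|\le R_0$, let $t_1>\ell$ be the time at which the line leaves the ball of radius $R_0+1$. Then $\gamma(t)=y+t\omega$ near $t_1$, and $\gamma$ lies inside that ball just before $t_1$. But a geodesic which reaches $y'$ from within the ball continues as a straight line and never returns. This is a contradiction. Therefore $y'=y+\ell\omega$ and $\ell=|y-y'|$.

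The ball thus has the Euclidean boundary distance function. By the boundary rigidity of Euclidean balls (Gromov \cite[5.5.B]{Gr}; see also \cite{BI}), it is isometric to the Euclidean ball. Hence $g$ is flat.
\end{proof}

\section{Proof of Theorem \ref{th3}}

Let $s=(m-1)\vartheta(p)$ if $\Og=\emptyset$, and $s=m\vartheta(p)$ otherwise. Let $b(\lam)=\theta(\lam)\la\lam\ra^{-s}$, where $\theta$ is smooth, vanishes for $\lam\le1/2$ and equals $1$ for $\lam\ge1$. By Theorem \ref{th1} (1), it suffices to bound $Wb(|D|)$ in $L^p$. We use \eqref{time} with $a=b(|\cdot|)$.

\subsection{Reduction to a bounded time interval}

We call a kernel \emph{admissible} if it is bounded by a constant times
\[
\la y\ra^{1-m}\la|x|-|y|\ra^{-3/2}\ \ (|x|\le|y|),\qquad
\la y\ra^{1-m}\la|x|-|y|\ra^{-m-1}\ \ (|x|\ge|y|).
\]
By Schur's test, admissible kernels define bounded operators in every $L^p$. Let $u_0(t;x,y)$ and $v(t;x,y)$ be the kernels of $u\mapsto u_0(t)$ and $u\mapsto v(t)$.

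\begin{lemma}\label{lloc}
There is $L>1$ such that, for $x\in B\cap\Omega$, $t\le0$ and $|t+|y||\ge L-1$,
\[
|\pa_{t,x}^\gamma u_0(t;x,y)|+|\pa_{t,x}^\gamma v(t;x,y)|\le C_{\gamma N}\la y\ra^{-\frac{m-1}2}\la t+|y|\ra^{-N}
\]
for all $\gamma$ and $N$.
\end{lemma}

\begin{proof}
We have $u_0(t;x,y)=\int e^{-it\lam}b(\lam)e_0(\lam,x-y)d\lam$. For large $|y|$, insert \eqref{ker} and integrate by parts in $\lam$. For bounded $|y|$, use non-stationary phase in $\xi$. This proves the bound for $u_0$. By (G3), on $B\cap\Omega$,
\[
v(t)=-\int_0^\infty\zeta(t')S(t')Qu_0(t-t')dt'-\int e^{-it\lam}b(\lam)G^\sharp(\lam)Qe_0(\lam)u\,d\lam .
\]
The first term inherits the bound for $u_0$ after $L$ is enlarged. In the second, factor $e^{\pm i\lam|y|}$ out of \eqref{ker} when $|y|$ is large, and integrate by parts. This is allowed because $G^\sharp$ decays rapidly with all its derivatives.
\end{proof}

Put $d=(1-\chi_1)v$ and $f=Q_1v$. By \eqref{time} and \eqref{far},
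\begin{equation}\label{split}
Wb(|D|)u=Jb(|D|)u+\chi_1v(0)+\int_{-\infty}^0S_0(-t)f(t)dt ,
\end{equation}
and $(\pa_t^2-\Delta)d=f$. The first term on the right is bounded in $L^p$.

Decompose $u$ into pieces supported in the shells $R\le|y|<R+1$, $R=0,1,\dots$, and put $t_\pm=-R\pm L$. By Lemma \ref{lloc} and \eqref{decay}, the times outside $[t_-,t_+]$ contribute to the integral in \eqref{split} a kernel bounded by
\[
C\la y\ra^{-\frac{m-1}2}\int_0^\infty\la t-|y|\ra^{-N}\la t\ra^{-\frac{m-1}2}\la t-|x|\ra^{-\frac32}1_{\{|x|\le t+C\}}\,dt .
\]
This is admissible, uniformly in $R$. Moreover, by \eqref{time} and Lemma \ref{lloc},
\begin{equation}\label{vsm}
\|(1+H)^k\vec v(t_-;\cdot,y)\|_{L^2}\le C_k\la y\ra^{-\frac{m-1}2},\qquad k=0,1,\dots.
\end{equation}

\subsection{Estimate for bounded $R$}

Let $R\le R_*$, where the large constant $R_*>L$ is fixed below. The term $\chi_1v(0)$ and the integral over $[t_-,0]$ in \eqref{split} are supported in a fixed ball. So we only need to bound $Wb(|D|)$ from $L^p_{\rm comp}$ to $L^p_{\rm loc}(\overline\Omega)$.

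Suppose first that $s=m\vartheta(p)$. For $p\le2$, $b(|D|)$ maps $L^p$ to $L^2$, and $W$ is unitary. For $p\ge2$, $Wb(|D|)$ maps $L^2$ to the domain of $H^{s/2}$, which is contained in $L^p(\Omega)$.

If $\Og=\emptyset$, write
\[
Wb(|D|)u=[\Ub(-t_-)(J\vec u_0(t_-)+\vec v(t_-))]_1 .
\]
By \eqref{vsm}, this is locally a sum of Fourier integral operators of order $-s$ and a smoothing operator. Theorem \ref{sss} (1) applies.

\subsection{Estimate for large $R$}

Let $R>R_*$. The kernel of $\chi_1v(0)$ is admissible by Lemma \ref{lloc}. By Duhamel's formula, the remaining integral over $[t_-,t_+]$ equals $[\Ub_0(R-L)\vec c\,]_1$, where $\vec c=\vec d(t_+)-\Ub_0(2L)\vec d(t_-)$. Since $\vec v+J\vec u_0$ evolves by $\Ub$, we have $\vec c=\mathbf K\vec u_0(t_-)+\mathbf K'\vec v(t_-)$, with
\begin{align*}
\mathbf K&=(1-\chi_1)\bigl(\Ub(2L)J-J\Ub_0(2L)\bigr),\\
\mathbf K'&=(1-\chi_1)\Ub(2L)-\Ub_0(2L)(1-\chi_1).
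\end{align*}
These operators do not depend on $R$. By finite propagation speed, their kernels have compact support. The term with $\mathbf K'$ is admissible by \eqref{vsm} and \eqref{decay}. We are left with
\[
Y_Ru=[\Ub_0(R-L)\,\mathbf K\,\vec u_0(-R-L)]_1 .
\]

The operator $\mathbf K$ is bounded on every Sobolev space $H^\sigma\times H^{\sigma-1}$, because both cut-offs vanish near $\Og$. By \eqref{ker}, $\vec u_0(t_-;\cdot,y)$ is $O(R^{-(m-1)/2})$ in a local Sobolev norm of negative order. Hence there is $L'$ such that the kernel of $Y_R$ vanishes for $|x|\ge R+L'$, and is admissible for $|x|\le R-L'$ by the remark after \eqref{decay}. The shells $||x|-R|<L'$ have bounded overlap. It thus suffices to bound $Y_R$ between these shells, uniformly in $R$.

Parametrize both shells by $(R+\rho)\omega$, with $(\rho,\omega)$ in a fixed compact part of $\R\times\mathbb S^{m-1}$. This changes both $L^p$ norms by the same factor $R^{(m-1)/p}$, up to constants. In these coordinates $Y_R=\mathcal E_R\mathbf K\mathcal I_R$, where
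\[
\mathcal I_Ru=R^{-\frac{m-1}2}\vec u_0(-R-L),\qquad
\mathcal E_R\vec c=R^{\frac{m-1}2}[\Ub_0(R-L)\vec c\,]_1 ,
\]
and the intermediate variable $z$ is restricted to a fixed ball.

By \eqref{ker}, the kernel of $(1-\theta(|D|))\Ub_0(R-L)$ on the shell is $O(R^{-(m-1)/2})$, with all derivatives in $z$. This part contributes an admissible kernel, and we drop it. By \eqref{ker} again, the rest of $\mathcal E_R$, and $\mathcal I_R$, are then oscillatory integrals in $\lam$, up to uniformly smoothing terms. Their phases are $\pm\lam(\phi_R+{\rm const})$, where
\[
\phi_R(z,\rho,\omega)=|(R+\rho)\omega-z|-R .
\]
The amplitudes are bounded uniformly in $R$ as symbols. Their orders are $\frac{m-1}2-s$ and $\frac{m+1}2-s$ for the two components of $\mathcal I_R$, and $\frac{m-1}2$ and $\frac{m-3}2$ for those of $\mathcal E_R$.

The function $\phi_R$ is smooth in $1/R$ up to $1/R=0$, where it equals $\rho-z\cdot\omega$. This is the phase of the Radon transform, whose canonical relation is a local graph. Choose $R_*$ so large that the same holds for all $R\ge R_*$. Then $\mathcal I_R$ and $\mathcal E_R$ form compact families of Fourier integral operators associated with local canonical graphs. Their orders are $(-s,1-s)$ and $(0,-1)$ respectively.

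It follows that $Y_R$ is uniformly bounded from $H^\sigma$ to $H^{\sigma+s}$ on the $m$-dimensional cylinder. Let $s=m\vartheta(p)$. For $p\le2$ take $\sigma=-s$ and use $L^p\subset H^{-s}$ and $L^2\subset L^p$. For $p\ge2$ take $\sigma=0$ and use $L^p\subset L^2$ and $H^s\subset L^p$. This proves statement (1) when $\Og\ne\emptyset$.

If $\Og=\emptyset$, the entries of $\mathbf K$ are themselves sums of Fourier integral operators associated with canonical graphs. Then $Y_R$ is a finite sum of such operators of order $-s$, in a compact family. Theorem \ref{sss} (1) bounds it uniformly for $s=(m-1)\vartheta(p)$. This proves the first part of statement (2), and with it statement (1) for $\Og=\emptyset$. The last assertion of (2) follows from Theorem \ref{th2}. \qed

\begin{thebibliography}{99}

\bibitem{Be} M. Beceanu, \textit{Structure of wave operators for a scaling-critical class of potentials}, Amer. J. Math. {\bf 136} (2014), 255--308.

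\bibitem{BI} D. Burago and S. Ivanov, \textit{Boundary rigidity and filling volume minimality of metrics close to a flat one}, Ann. of Math. {\bf 171} (2010), 1183--1211.

\bibitem{Bu} N. Burq, \textit{Lower bounds for shape resonances widths of long range Schr\"odinger operators}, Amer. J. Math. {\bf 124} (2002), 677--735.

\bibitem{CV} F. Cardoso and G. Vodev, \textit{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds II}, Ann. Henri Poincar\'e {\bf 3} (2002), 673--691.

\bibitem{Ch} J. Chazarain, \textit{Construction de la param\'etrix du probl\`eme mixte hyperbolique pour l'\'equation des ondes}, C. R. Acad. Sci. Paris {\bf 276} (1973), 1213--1215.

\bibitem{CMY} H. Cheng, C. Miao and X. Yao, \textit{Endpoint mapping properties of wave operators for Schr\"odinger operators in dimensions $n\ge3$}, arXiv:2610.00869.

\bibitem{DGZ} P. D'Ancona, X. Gao and J. Zhang, \textit{$L^p$ bounds for wave operators with critical electromagnetic potentials}, arXiv:2609.07464.

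\bibitem{DMSY} G. Dell'Antonio, A. Michelangeli, R. Scandone and K. Yajima, \textit{The $L^p$ boundedness of wave operators for the three-dimensional multi-centre point interaction}, arXiv:1704.04263.

\bibitem{Du} J. J. Duistermaat, \textit{Fourier integral operators}, Birkh\"auser, Boston (1996).

\bibitem{GG} M. Goldberg and W. Green, \textit{The $L^p$ boundedness of wave operators for Schr\"odinger operators with threshold singularities}, Adv. Math. {\bf 303} (2016), 360--389.

\bibitem{Gr} M. Gromov, \textit{Filling Riemannian manifolds}, J. Differential Geom. {\bf 18} (1983), 1--147.

\bibitem{GHS} C. Guillarmou, A. Hassell and A. Sikora, \textit{Restriction and spectral multiplier theorems on asymptotically conic manifolds}, Anal. PDE {\bf 6} (2013), 893--950.

\bibitem{Gu} V. Guillemin, \textit{Sojourn times and asymptotic properties of the scattering matrix}, Publ. RIMS Kyoto Univ. {\bf 12} Suppl. (1977), 69--88.

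\bibitem{HN} P. Hartman and L. Nirenberg, \textit{On spherical image maps whose Jacobians do not change sign}, Amer. J. Math. {\bf 81} (1959), 901--920.

\bibitem{HT} A. Hoshiya and K. Taira, \textit{Modified wave operators are unbounded on $L^p$ for $p\ne2$}, arXiv:2609.29729.

\bibitem{Ik} M. Ikawa, \textit{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier {\bf 38} (1988), 113--146.

\bibitem{Ka} T. Kato, \textit{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. {\bf 162} (1966), 258--279.

\bibitem{MS} R. Melrose and J. Sj\"ostrand, \textit{Singularities of boundary value problems I, II}, Comm. Pure Appl. Math. {\bf 31} (1978), 593--617, and {\bf 35} (1982), 129--168.

\bibitem{NZ} S. Nonnenmacher and M. Zworski, \textit{Quantum decay rates in chaotic scattering}, Acta Math. {\bf 203} (2009), 149--233.

\bibitem{Ra} J. Ralston, \textit{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. {\bf 51} (1976), 219--242.

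\bibitem{RS3} M. Reed and B. Simon, \textit{Methods of modern mathematical physics III, Scattering theory}, Academic Press, New York (1979).

\bibitem{Ru} M. Ruzhansky, \textit{On the sharpness of Seeger--Sogge--Stein orders}, Hokkaido Math. J. {\bf 28} (1999), 357--362.

\bibitem{Sa} E. Sawyer, \textit{Weighted inequalities for the one-sided Hardy--Littlewood maximal functions}, Trans. Amer. Math. Soc. {\bf 297} (1986), 53--61.

\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \textit{Regularity properties of Fourier integral operators}, Ann. of Math. {\bf 134} (1991), 231--251.

\bibitem{Va} B. R. Vainberg, \textit{Asymptotic methods in equations of mathematical physics}, Gordon and Breach, New York (1989).

\bibitem{Vo} G. Vodev, \textit{Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. {\bf 287} (2014), 825--835.

\bibitem{Y1} K. Yajima, \textit{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan {\bf 47} (1995), 551--581.

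\bibitem{Y2} K. Yajima, \textit{Remarks on $L^p$-boundedness of wave operators for Schr\"odinger operators with threshold singularities}, Doc. Math. {\bf 21} (2016), 391--443.

\end{thebibliography}
\end{document}
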